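\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\NN}{{\mathbb N}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\bq}{{\bf q}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bm}{{\bf m}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}

\begin{document}

\title{Automorphisms and isomorphisms of noncommutative Hardy algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
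Davidson and Pitts showed in 1998 that the automorphism group of the noncommutative analytic Toeplitz algebra $F_n^\infty$ maps onto the M\"obius group of the unit ball of $\CC^n$. They called the elements of the kernel quasi-inner, and it remained open whether these are inner. We prove that they are.

More generally, we find all algebraic isomorphisms between the Hardy algebras $F^\infty({\bf D_q^m})$ of noncommutative polydomains defined by polynomials. Each is the product of a M\"obius automorphism, a linear change of variables, and an inner automorphism, and is therefore completely bounded. We deduce a complete isomorphism invariant for these algebras. The proofs rest on Popescu's universal model and Berezin transforms. For the noncommutative disc algebra $\cA_n$, $n\geq 2$, the answer is the opposite one: it has continuum many quasi-inner automorphisms which are distinct modulo inner automorphisms.
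\end{abstract}

\maketitle

\section*{Contents}
{\it
\quad Introduction
\begin{enumerate}
\item[1.] Universal models and Hardy algebras
\item[2.] Quasi-inner automorphisms
\item[3.] Berezin transforms near the boundary
\item[4.] Isomorphisms and classification
\item[5.] Outer automorphisms of the noncommutative disc algebra
\end{enumerate}
\quad References
}

\section*{Introduction}

We write $B(\cH)$ for the bounded operators on a Hilbert space $\cH$, and $\FF_n^+$ for the free monoid on $g_1,\ldots,g_n$, where $n<\infty$. Homomorphisms of algebras are complex linear and unital, and are not assumed continuous. A noncommutative polynomial $q=\sum_{\sigma\in\FF_n^+}a_\sigma Z_\sigma$ is {\it positive regular} when it has no constant term, $a_\sigma\geq0$ for all $\sigma$, and $a_{g_j}>0$ for all $j$. For $X\in B(\cH)^n$, put $\Phi_{q,X}(Y):=\sum a_\sigma X_\sigma YX_\sigma^*$.

Let $\bq=(q_1,\ldots,q_k)$, where $q_i$ is positive regular in $n_i$ variables, and let $\bm\in\NN^k$. The {\it polydomain} ${\bf D_q^m}(\cH)$ consists of the tuples ${\bf X}=(X_1,\ldots,X_k)$, $X_i\in B(\cH)^{n_i}$, such that entries of different $X_i$ commute and
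$$
{\bf\Delta}_{\bf X}^{\bf s}:=(id-\Phi_{q_1,X_1})^{s_1}\cdots(id-\Phi_{q_k,X_k})^{s_k}(I)\geq0,\qquad 0\leq s_i\leq m_i.
$$
Popescu \cite{Po-poly} showed that one tuple ${\bf W}$ of weighted shifts is a universal model for the polydomain. It generates a weakly closed algebra $F^\infty({\bf D_q^m})$, and the positivity of the defects of a pure tuple yields, through its Berezin kernel, a completely contractive representation of this algebra. We use these ideas for a problem which is not considered in \cite{Po-poly}: to describe all isomorphisms between the algebras $F^\infty({\bf D_q^m})$.

When $k=n_1=m_1=1$ and $q_1=Z$, the algebra is $H^\infty$, and its automorphisms are the compositions with M\"obius maps. When $k=m_1=1$ and $q_1=Z_1+\cdots+Z_n$, it is the algebra $F_n^\infty$, also written ${\mathcal L}_n$, generated by the left creation operators $S_1,\ldots,S_n$ on the full Fock space \cite{Po-von}. Davidson and Pitts \cite{DP} constructed a homomorphism of $\Aut(F_n^\infty)$ onto $\Aut(\BB_n)$, which is split by the unitaries of Voiculescu \cite{V}. They called the automorphisms in its kernel {\it quasi-inner}. This left one question in the description of $\Aut(F_n^\infty)$:
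\begin{center}
{\it Is every quasi-inner automorphism inner?}
\end{center}
The closest work we know is that of Salomon, Shalit, and Shamovich \cite{SSS}. They represented automorphisms by free biholomorphisms of the similarity envelope of the noncommutative ball. They also proved a spectral version of Cartan's uniqueness theorem, by which a quasi-inner automorphism moves each irreducible tuple of matrices to a similar tuple. The similarity depends on the tuple, and the result does not produce an element of the algebra. The infinitesimal problem, on innerness of derivations, has been studied by Huang and Ma \cite{HM}.

For other domains, the results known to us require the isomorphism to be isometric or completely isometric. See Arias and Latr\'emoli\`ere \cite{AL1}, \cite{AL2} and Popescu \cite{Po-class} for $k=1$, and \cite{Po-aut}, \cite{Po-polyball} for the ball and the polyball. Bounded isomorphisms are classified in \cite{SSS} for homogeneous subvarieties of the ball, but the natural embedding of ${\bf D}_q^1$ into a ball is homogeneous only when $q$ is linear.

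In Section 1, we realize the universal model on a space of power series. We show that the algebra $F^\infty({\bf D_q^m})$ does not depend on $\bm$, up to equivalence of norms, and that every isomorphism $\Theta$ induces a biholomorphic map $\widehat\Theta$ between the scalar parts of the polydomains.

In Section 2, we answer the question above affirmatively, for every polydomain: an automorphism $\Theta$ is inner if and only if $\widehat\Theta=id$ (Theorem \ref{inner}). In particular,
$$
\Aut(F_n^\infty)\cong\Inn(F_n^\infty)\rtimes\Aut(\BB_n),
$$
and every automorphism of $F_n^\infty$ is a similarity.

In Section 3, we use Berezin transforms to compare a domain with the noncommutative ball near a boundary point. We deduce that an isomorphism can move the origin only in those factors whose weights are equivalent, after rescaling, to the weights of the ball (Theorem \ref{origin}).

In Section 4, we prove that every isomorphism $\Theta:F^\infty({\bf D_q^m})\to F^\infty({\bf D_p^l})$ has the form
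$$
\Theta(\varphi)=U\,\Lambda(\Psi(\varphi))\,U^{-1},
$$
where $\Psi$ is a M\"obius automorphism, $\Lambda$ is a linear change of variables, and $U$ is an invertible element (Theorem \ref{main}). We then classify the algebras by the growth of their weights along periodic words (Theorem \ref{class}).

In Section 5, we turn to the norm closed unital algebra $\cA_n$ generated by $S_1,\ldots,S_n$, $n\geq2$. Its quasi-inner automorphisms are implemented by invertible elements of $F_n^\infty$, but they form continuum many classes modulo $\Inn(\cA_n)$ (Theorem \ref{disc}).

\section{Universal models and Hardy algebras}

We recall what we need from \cite{Po-poly}, establish some algebraic properties of the Hardy algebras, and attach a biholomorphic map to each isomorphism.

Write $q_i=\sum_\sigma a_{i,\sigma}Z_{i,\sigma}$. The variables $Z_{i,1},\ldots,Z_{i,n_i}$ form the $i$th {\it block}, and variables from different blocks commute. Let $P=P_\bq:=\FF_{n_1}^+\times\cdots\times\FF_{n_k}^+$. For $\alpha=(\alpha_1,\ldots,\alpha_k)\in P$, the monomial $Z_\alpha:=Z_{1,\alpha_1}\cdots Z_{k,\alpha_k}$ has {\it multidegree} $(|\alpha_1|,\ldots,|\alpha_k|)$ and degree $|\alpha|:=\sum|\alpha_i|$. The algebra of polynomials is denoted by $\CC[P]$, and the coefficient of $Z_\alpha$ in a formal series $h$ by $c_\alpha(h)$. A polynomial is {\it multihomogeneous} if all its terms have the same multidegree. Set
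$$
b_{i,\sigma}^{(m)}:=\sum_{l\geq0}\binom{l+m-1}{m-1}\sum_{\sigma_1\cdots\sigma_l=\sigma}a_{i,\sigma_1}\cdots a_{i,\sigma_l},
\qquad b_\alpha^{(\bm)}:=\prod_{i=1}^kb_{i,\alpha_i}^{(m_i)},
$$
so that the empty word has weight $1$. The series with $\sum|c_\alpha(h)|^2/b_\alpha^{(\bm)}<\infty$ form a Hilbert space $F^2_{\bq,\bm}$. The universal model consists of the operators ${\bf W}_{i,j}$ of left multiplication by $Z_{i,j}$ on this space. The Hardy algebra $F^\infty({\bf D_q^m})$ is the algebra of series which act boundedly by left multiplication, with the operator norm. A tuple ${\bf T}\in{\bf D_q^m}(\cH)$ is {\it pure} if $\Phi_{q_i,T_i}^N(I)\to0$ strongly for each $i$.

\begin{theorem}[{\cite[Sections 2 and 3]{Po-poly}}]\label{popescu}
The tuple ${\bf W}$ is a pure element of the polydomain. The algebra $F^\infty({\bf D_q^m})$ is WOT-closed, and each of its elements is the strong limit of the bounded sequence of its Ces\`aro means. If ${\bf T}\in{\bf D_q^m}(\cH)$ is pure, then the Berezin kernel
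$$
{\bf K_T}x:=\sum_{\alpha\in P}b_\alpha^{(\bm)}Z_\alpha\otimes({\bf\Delta}_{\bf T}^{\bm})^{1/2}T_\alpha^*x,\qquad x\in\cH,
$$
is an isometry. The Berezin transform ${\bf B_T}[\varphi]:={\bf K}_{\bf T}^*(\varphi\otimes I){\bf K_T}$ is a completely contractive homomorphism of $F^\infty({\bf D_q^m})$, which is WOT-continuous on bounded sets and sends $Z_{i,j}$ to $T_{i,j}$.
\end{theorem}

When $\bm=(1,\ldots,1)$ we omit it, and write $b_\alpha$, ${\bf D_q}$, $F_\bq^2$, and $F_\bq^\infty$. The norms of the last two spaces are denoted by $\|\cdot\|_2$ and $\|\cdot\|$. Clearly $\|\varphi\|_2\leq\|\varphi\|$.

\begin{lemma}\label{weights}
There is $\kappa\geq1$ such that
\begin{equation}\label{qm}
b_\alpha b_\beta\leq b_{\alpha\beta}\leq\kappa^2b_\alpha b_\beta,\qquad\alpha,\beta\in P.
\end{equation}
If $g$ is a multihomogeneous polynomial and $h$ is any series, then
\begin{equation}\label{mh}
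\kappa^{-1}\|g\|_2\|h\|_2\leq\|gh\|_2\leq\|g\|_2\|h\|_2.
\end{equation}
In particular, $\|g\|=\|g\|_2$.
\end{lemma}

\begin{proof}
It is enough to prove \eqref{qm} for $k=1$. The factorizations of $\alpha\beta$ which have a cut between $\alpha$ and $\beta$ contribute $b_\alpha b_\beta$ to $b_{\alpha\beta}$. Any other factorization has a factor $\sigma\sigma'$, where $\alpha=\alpha'\sigma$, $\beta=\sigma'\beta'$, and $\sigma,\sigma'$ are nonempty. For given $\sigma,\sigma'$, these contribute
$$
b_{\alpha'}a_{\sigma\sigma'}b_{\beta'}\leq\frac{a_{\sigma\sigma'}}{b_\sigma b_{\sigma'}}\,b_\alpha b_\beta.
$$
Only finitely many $a_{\sigma\sigma'}$ are nonzero, so \eqref{qm} follows. It implies \eqref{mh}, because $(\alpha,\beta)\mapsto\alpha\beta$ is injective once the multidegree of $\alpha$ is fixed.
\end{proof}

For $F_n^\infty$ all weights equal $1$, and $\kappa=1$. In general, \eqref{qm} shows that the {\it growth function}
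\begin{equation}\label{tau}
\tau_\bq(\alpha):=\lim_{N\to\infty}(b_{\alpha^N})^{1/N}\quad\text{exists, and}\quad b_\alpha\leq\tau_\bq(\alpha)\leq\kappa^2b_\alpha.
\end{equation}

\begin{proposition}\label{indep}
The algebras $F^\infty({\bf D_q^m})$ and $F_\bq^\infty$ consist of the same series. The identity map between them is completely bounded and $w^*$-continuous in both directions.
\end{proposition}

\begin{proof}
The universal model of ${\bf D_q^m}$ is a pure element of ${\bf D_q}$. The Berezin transform at this element is a complete contraction on $F_\bq^\infty$ which fixes the polynomials. By Ces\`aro summation, it maps each series to the same series in $F^\infty({\bf D_q^m})$.

Conversely, the nonzero terms of $b_{i,\sigma}^{(m)}$ have $|\sigma|/\deg q_i\leq l\leq|\sigma|$. Hence $b_{i,\sigma}^{(m)}$ is comparable to $(1+|\sigma|)^{m-1}b_{i,\sigma}$. Let $\gamma\in P$ have multidegree $(N,\ldots,N)$. By \eqref{qm}, $b_{\alpha\gamma}^{(\bm)}$ is comparable to $b_\alpha b_\gamma^{(\bm)}$ for $|\alpha|\leq N$, with constants independent of $\alpha$ and $N$. If $\varphi$ is in the unit ball of $F^\infty({\bf D_q^m})$ and $h$ is a polynomial of degree at most $N$, then
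$$
\sum_{|\alpha|\leq N}\frac{|c_\alpha(\varphi h)|^2}{b_\alpha}
\leq Cb_\gamma^{(\bm)}\|\varphi hZ_\gamma\|^2_{F^2_{\bq,\bm}}
\leq Cb_\gamma^{(\bm)}\|hZ_\gamma\|^2_{F^2_{\bq,\bm}}\leq C'\|h\|_2^2.
$$
Now let $N\to\infty$. The same estimate holds for matrices $\varphi$ and columns $h$. On bounded sets both $w^*$-topologies are the topology of coefficientwise convergence, so the Krein--Smulian theorem gives the last assertion.
\end{proof}

From now on we work with $F_\bq^\infty$. Let $J_N$ be the ideal of its elements which have no terms of degree less than $N$. Put
$$
\rho_i(\zeta):=\sum_\sigma a_{i,\sigma}|\zeta_\sigma|^2,\qquad
\Omega_i:=\{\zeta\in\CC^{n_i}:\rho_i(\zeta)<1\},\qquad
\Omega_\bq:=\Omega_1\times\cdots\times\Omega_k.
$$
These are bounded complete Reinhardt domains. For $\lambda\in\Omega_\bq$ we have $\sum b_\alpha|\lambda_\alpha|^2=\prod(1-\rho_i(\lambda_i))^{-1}$. Thus $\varphi(\lambda):=\sum c_\alpha(\varphi)\lambda_\alpha$ is holomorphic on $\Omega_\bq$ for $\varphi\in F_\bq^\infty$, and $\varphi\mapsto\varphi(\lambda)$ is a character, namely the Berezin transform at $\lambda$. Observe that $\varphi$ is determined modulo $J_2$ by the value and the derivative of this function at $0$. The rotations $Z_{i,j}\mapsto e^{{\rm i}\theta_{i,j}}Z_{i,j}$ form a torus $\TT_\bq$. It acts on $\Omega_\bq$, and on $F_\bq^\infty$ by unitarily implemented automorphisms.

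\begin{lemma}\label{alg}
The following statements hold.
\begin{enumerate}
\item[(i)] $J_N=\sum_{|\alpha|=N}Z_\alpha F_\bq^\infty$.
\item[(ii)] If $\chi$ is a character of $F_\bq^\infty$ and $\lambda:=(\chi(Z_{i,j}))\in\Omega_\bq$, then $\chi(\varphi)=\varphi(\lambda)$ for all $\varphi$.
\item[(iii)] $F_\bq^\infty$ has no nonzero quasinilpotent elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Pi_{i,N}$ delete the terms of degree at least $N$ in the $i$th block. Averaging over rotations shows that $\|\Pi_{i,N}\|\leq N$ on $F_\bq^\infty$. With $\Pi_N:=\Pi_{k,N}\cdots\Pi_{1,N}$, we have
\begin{equation}\label{split}
\varphi-\Pi_N\varphi=\sum_{i=1}^k(id-\Pi_{i,N})\Pi_{i-1,N}\cdots\Pi_{1,N}\varphi.
\end{equation}
The $i$th summand $\psi$ has norm at most $(N+1)^k\|\varphi\|$, and $\psi=\sum_{|\sigma|=N}Z_{i,\sigma}\psi_\sigma$ for unique series $\psi_\sigma$. By \eqref{mh},
\begin{equation}\label{div}
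\sum_{|\sigma|=N}b_{i,\sigma}^{-1}\|\psi_\sigma h\|_2^2\leq\kappa^2\|\psi h\|_2^2,\qquad h\in\CC[P].
\end{equation}
Hence $\psi_\sigma\in F_\bq^\infty$. Applying the case $N=1$ repeatedly, we obtain (i).

For $\chi$ as in (ii), relation \eqref{div} and the Cauchy--Schwarz inequality give
$$
|\chi(\psi)|\leq\Big\|\sum_{|\sigma|=N}\lambda_{i,\sigma}\psi_\sigma\Big\|
\leq\kappa\|\psi\|\Big(\sum_{|\sigma|=N}b_{i,\sigma}|\lambda_{i,\sigma}|^2\Big)^{1/2}.
$$
The last sum decays geometrically in $N$, because $t\lambda_i\in\Omega_i$ for some $t>1$. By \eqref{split}, $\chi(\varphi)=\lim\chi(\Pi_N\varphi)=\varphi(\lambda)$.

Finally, let $g$ be the nonzero multihomogeneous component of $\varphi\neq0$ whose multidegree is lexicographically least. Then $g^N$ is a component of $\varphi^N$, so $\|\varphi^N\|\geq\|g^N\|_2\geq\kappa^{1-N}\|g\|_2^N$. This proves (iii).
\end{proof}

We call a homomorphism $\Theta:F_\bq^\infty\to F_\bp^\infty$ {\it centered} if $\Theta(Z_{i,j})\in J_1$ for all $i,j$. By (i), a centered homomorphism maps $J_N$ into $J_N$ for every $N$. By (iii), the Hardy algebras are semisimple. Johnson's theorem \cite{J} states that a homomorphism of a Banach algebra onto a semisimple Banach algebra is continuous. Therefore all isomorphisms between Hardy algebras are bounded.

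For $F_n^\infty$, the next result is due to Davidson and Pitts \cite{DP}.

\begin{proposition}\label{hat}
Let $\Theta:F_\bq^\infty\to F_\bp^\infty$ be an isomorphism. Then $\widehat\Theta(\mu):=(\Theta(Z_{i,j})(\mu))_{i,j}$ defines a biholomorphic map of $\Omega_\bp$ onto $\Omega_\bq$, and $\Theta(\varphi)(\mu)=\varphi(\widehat\Theta(\mu))$ for all $\varphi\in F_\bq^\infty$.
\end{proposition}

\begin{proof}
Since $\Phi_{q_i,{\bf W}_i}(I)\leq I$, we have
\begin{equation}\label{uz}
\|u_\zeta\|^2\leq\rho_i(\zeta),\qquad\text{where }\ u_\zeta:=\sum_\sigma a_{i,\sigma}\overline{\zeta_\sigma}Z_{i,\sigma},\quad\zeta\in\CC^{n_i}.
\end{equation}
Let $\zeta$ be the $i$th component of $\widehat\Theta(\mu)$, and put $\psi:=\Theta(u_\zeta)$. Characters are contractive, so $\rho_i(\zeta)=\psi(\mu)\leq\rho_i(\zeta)^{1/2}$ and $\rho_i(\zeta)\leq1$.

Suppose that $\rho_i(\zeta)=1$. Then $|\psi|\leq1$ on $\Omega_\bp$ and $\psi(\mu)=1$, so $\psi(0)=1$ by the maximum principle. As $\psi\neq1$, we can write $\psi=1+g+\cdots$, where $g\neq0$ is the homogeneous part of least positive degree. Then $\psi^N=1+Ng+\cdots$, which contradicts $\|\psi^N\|\leq\|\Theta\|$.

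Thus $\widehat\Theta(\mu)\in\Omega_\bq$, and the formula follows from Lemma \ref{alg}(ii). The same argument applies to $\Theta^{-1}$ and provides the inverse of $\widehat\Theta$.
\end{proof}

\section{Quasi-inner automorphisms}

An automorphism $\Theta$ of $F_\bq^\infty$ is {\it quasi-inner} if $\widehat\Theta=id$. We show that such an automorphism is conjugation by a formal series, and then that this series and its inverse are bounded.

\begin{lemma}\label{der}
Let $D$ be a derivation of $\CC[P]$ which raises the degree by $r\geq1$. If $\|D(Z_\alpha)\|_2\leq C\|Z_\alpha\|_2$ for all $\alpha\in P$, then there is a homogeneous polynomial $h$ of degree $r$ such that $D(g)=hg-gh$ for all $g\in\CC[P]$.
\end{lemma}

\begin{proof}
If $Z_\beta$ occurs in $D(Z_\alpha)$, then $\alpha=\alpha'x\alpha''$ and $\beta=\alpha'\sigma\alpha''$, where $x$ is a generator of $P$ and $|\sigma|=r+1$. By \eqref{qm}, $b_\beta\leq\kappa^4(b_\sigma/b_x)b_\alpha$. Consequently, the unweighted sums $\sum_\beta|c_\beta(D(Z_\alpha))|^2$ are bounded in $\alpha$.

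Embed $P$ in the product $G$ of the free groups of ranks $n_1,\ldots,n_k$, and identify $Z_\alpha$ with $\alpha\in\CC[G]\subset\ell^2(G)$. The maps
$$
A_\alpha\xi:=\alpha\xi\alpha^{-1}+D(\alpha)\alpha^{-1},\qquad\alpha\in P,
$$
are surjective isometries of $\ell^2(G)$, and $A_\alpha A_\beta=A_{\alpha\beta}$. The set $E:=\{A_\alpha0:\alpha\in P\}$ is bounded, so it lies in a unique closed ball of least radius. Let $\xi$ be its center. The smallest ball containing $A_\alpha E$ has the same radius and has center $A_\alpha\xi$. Since $A_\alpha E\subset E$, uniqueness gives $A_\alpha\xi=\xi$. In other words,
\begin{equation}\label{cob}
D(\alpha)=\xi\alpha-\alpha\xi,\qquad\alpha\in P.
\end{equation}

Let $\gamma\in G\setminus P$ be noncentral. Choose $i$ with $n_i\geq2$ and $\gamma_i\neq1$, and a generator $x$ of $\FF_{n_i}^+$ such that the reduced word $\gamma_i$ does not end in $x^{\pm1}$. There is no cancellation in $\gamma x^N$, so $\gamma x^N\notin P$ for $N\geq1$. Evaluating \eqref{cob} with $\alpha=x^N$ at the point $\gamma x^N$, we get $\xi(\gamma)=\xi(x^{-N}\gamma x^N)$. These conjugates are distinct, because $\gamma_i$ is not a power of $x$. Hence $\xi(\gamma)=0$.

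Central elements contribute nothing to \eqref{cob}, so we may replace $\xi$ by its restriction to $P$. Comparing degrees, we may then replace it by its part $h$ of degree $r$.
\end{proof}

The variables in blocks with $n_i=1$ are central. We say that a formal series is {\it normalized} if it becomes $1$ when all the other variables are set to zero. Such a series has a formal inverse, which is also normalized.

\begin{proposition}\label{formal}
Let $\Theta:\CC[P]\to F_\bq^\infty$ be a homomorphism which is bounded for the norm of $F_\bq^\infty$ and satisfies $\Theta(Z_{i,j})-Z_{i,j}\in J_2$ for all $i,j$. Then there is a normalized series $U$ such that $\Theta(g)=UgU^{-1}$ for all $g\in\CC[P]$.
\end{proposition}

\begin{proof}
Starting from $\Theta_1:=\Theta$, we construct bounded homomorphisms $\Theta_r$ such that $\Theta_r(Z_{i,j})-Z_{i,j}\in J_{r+1}$. Given $\Theta_r$, we have
$$
\Theta_r(Z_\alpha)\equiv Z_\alpha+D(Z_\alpha)\pmod{J_{|\alpha|+r+1}},
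$$
where $D(Z_\alpha)$ is homogeneous of degree $|\alpha|+r$. Since $\Theta_r$ is multiplicative, $D$ is a derivation. By Lemma \ref{weights},
$$
\|D(Z_\alpha)\|_2\leq\|\Theta_r(Z_\alpha)\|\leq\|\Theta_r\|\,\|Z_\alpha\|_2.
$$
Lemma \ref{der} gives $D=[h_r,\cdot\,]$, with $h_r$ a homogeneous polynomial of degree $r$. The element $e^{h_r}$ is invertible in $F_\bq^\infty$. Therefore $\Theta_{r+1}:=e^{-h_r}\Theta_r(\cdot)e^{h_r}$ is again bounded, and $\Theta_{r+1}(Z_{i,j})-Z_{i,j}\in J_{r+2}$. No uniform bound on $\|\Theta_r\|$ is needed.

Each coefficient of $U_r:=e^{h_1}\cdots e^{h_r}$ is eventually constant. Let $U$ be the limit series. Passing to the limit coefficientwise in $\Theta(g)=U_r\Theta_{r+1}(g)U_r^{-1}$, we obtain $\Theta(g)=UgU^{-1}$. To normalize $U$, divide it by the central series obtained from it by setting the noncentral variables to zero.
\end{proof}

To separate $U$ from $U^{-1}$, we place between them a word which cannot overlap itself. In $\FF_n^+$, $n\geq2$, the word $\omega_N:=g_1^Ng_2$ has the property
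\begin{equation}\label{marker}
\alpha\omega_N\beta=\alpha'\omega_N\beta',\quad|\alpha|,|\alpha'|\leq N\qquad\Longrightarrow\qquad\alpha=\alpha',\quad\beta=\beta'.
\end{equation}
Indeed, if $|\alpha|<|\alpha'|$, the letter in position $|\alpha|+N+1$ is $g_2$ on the left and $g_1$ on the right.

\begin{lemma}\label{bounded}
Let $U$ be a normalized series such that $UgU^{-1}\in F_\bq^\infty$ and $\|UgU^{-1}\|\leq C\|g\|$ for all $g\in\CC[P]$.
\begin{enumerate}
\item[(i)] The series $U^{-1}$ is in $F_\bq^\infty$.
\item[(ii)] If $n_i\geq2$ for all $i$, then also $U\in F_\bq^\infty$, and $\|U\|\|U^{-1}\|\leq\kappa^2C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\omega\in P$ have $i$th component $\omega_N$ if $n_i\geq2$, and the empty word if $n_i=1$. Fix a polynomial $h$.

Suppose that $\alpha\omega\gamma=\omega\beta$ and $|\beta|\leq N$. Then $|\alpha|\leq N$, and \eqref{marker} shows that $Z_\alpha$ involves only central variables. As $U$ is normalized, $c_\alpha(U)=0$ unless $\alpha$ is the identity. Therefore $c_{\omega\beta}(UZ_\omega U^{-1}h)=c_\beta(U^{-1}h)$, and
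$$
\sum_{|\beta|\leq N}\frac{|c_\beta(U^{-1}h)|^2}{\kappa^2b_\omega b_\beta}
\leq\|UZ_\omega U^{-1}h\|_2^2\leq\frac{C^2\|h\|_2^2}{b_\omega}.
$$
Multiplying by $b_\omega$ and letting $N\to\infty$, we get $\|U^{-1}h\|_2\leq\kappa C\|h\|_2$. This proves (i).

Now assume that all $n_i\geq2$, and let $g$ be a polynomial of degree at most $N$. Relations \eqref{marker} and \eqref{qm} give $\|gZ_\omega\|^2\leq\|g\|_2^2/b_\omega$. Moreover, by \eqref{marker},
$$
c_{\alpha\omega\beta}(UgZ_\omega U^{-1}h)=c_\alpha(Ug)\,c_\beta(U^{-1}h),\qquad|\alpha|+|\beta|\leq N.
$$
Hence
$$
\sum_{|\alpha|+|\beta|\leq N}\frac{|c_\alpha(Ug)|^2|c_\beta(U^{-1}h)|^2}{\kappa^4b_\alpha b_\omega b_\beta}\leq\frac{C^2\|g\|_2^2\|h\|_2^2}{b_\omega}.
$$
In the limit, $\|Ug\|_2\|U^{-1}h\|_2\leq\kappa^2C\|g\|_2\|h\|_2$, which proves (ii).
\end{proof}

\begin{theorem}\label{inner}
For an automorphism $\Theta$ of $F^\infty({\bf D_q^m})$, the following statements are equivalent:
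\begin{enumerate}
\item[(i)] $\Theta$ is inner;
\item[(ii)] $\Theta$ is quasi-inner;
\item[(iii)] $\Theta(Z_{i,j})-Z_{i,j}\in J_2$ for all $i,j$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition \ref{indep}, we may work in $F_\bq^\infty$. The implications (i)$\implies$(ii)$\implies$(iii) are immediate. Assume (iii). Since $\Theta$ is bounded, Proposition \ref{formal} provides a normalized $U$ with $\Theta(\varphi)=U\varphi U^{-1}$ for polynomials $\varphi$. As $\Theta(J_N)\subset J_N$ for every $N$, this identity of formal series holds for all $\varphi\in F_\bq^\infty$. Consequently, $\Theta^{-1}(\varphi)=U^{-1}\varphi U$. Lemma \ref{bounded}(i) now applies both to $U$ and to $U^{-1}$, so $U$ is an invertible element of $F_\bq^\infty$.
\end{proof}

We shall use the following result of \cite{V} and \cite[Section 4]{DP}; see also \cite{Po-aut}. The unitarily implemented automorphisms of $F_n^\infty$ contain a subgroup which $\Psi\mapsto\widehat\Psi^{-1}$ maps isomorphically onto $\Aut(\BB_n)$. We call its elements the {\it M\"obius automorphisms} of $F_n^\infty$.

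\begin{corollary}\label{ball}
Let $n\geq2$. Every automorphism of $F_n^\infty$ has the form $\Theta=U\Psi(\cdot)U^{-1}$, where $\Psi$ is a M\"obius automorphism and $U$ is invertible in $F_n^\infty$. Moreover,
$$
\|\Theta\|=\|\Theta\|_{cb}=\|U\|\|U^{-1}\|\qquad\text{and}\qquad\Aut(F_n^\infty)\cong\Inn(F_n^\infty)\rtimes\Aut(\BB_n).
$$
\end{corollary}

\begin{proof}
Choose $\Psi$ with $\widehat\Psi=\widehat\Theta$, and apply Theorem \ref{inner} to $\Theta\Psi^{-1}$. We may assume that $U(0)=1$. Lemma \ref{bounded}(ii) with $\kappa=1$ gives $\|U\|\|U^{-1}\|\leq\|\Theta\|$, and clearly $\|\Theta\|_{cb}\leq\|U\|\|U^{-1}\|$.
\end{proof}

\section{Berezin transforms near the boundary}

We determine the factors in which an isomorphism can move the origin. The argument is a noncommutative version of the boundary scaling associated with the theorem of Wong and Rosay \cite{W}, \cite{Ro}.

We say that $q_i$ is {\it of ball type} if $\tau_\bq$ is multiplicative on the factor $\FF_{n_i}^+$ of $P$. The next lemma holds for every $q_i$. It maps the ball into the $i$th domain, and the domain back into the ball, with almost no loss in the derivative.

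\begin{lemma}\label{scale}
Fix $i$, put $n:=n_i$, and let $0<r<1$. There is $\delta_0>0$ with the following property. If $\zeta\in\Omega_i$ and $\delta:=1-\rho_i(\zeta)<\delta_0$, then there are $X_1,\ldots,X_n\in F_n^\infty$ and series $Y_1,\ldots,Y_n\in F_\bq^\infty$ in the variables of the $i$th block such that
\begin{enumerate}
\item[(i)] $\|\Phi_{q_i,X}(I)\|<1$ and $\sum_jY_jY_j^*\leq I$;
\item[(ii)] $X(0)=\zeta$, $Y(\zeta)=0$, and the derivatives of the scalar maps satisfy $Y'(\zeta)X'(0)=rI$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $i$ and assume that $\delta<1/2$. Let $\Sigma:=\{\sigma:a_\sigma>0\}$, and define the polynomials
$$
v_\sigma:=\sqrt{a_\sigma}\,(Z_\sigma-\zeta_\sigma),\qquad u:=\sum_{\sigma\in\Sigma}\sqrt{a_\sigma}\,\overline{\zeta_\sigma}\,v_\sigma=u_\zeta-\rho(\zeta).
$$
For every $n$-tuple $T$ of operators,
\begin{equation}\label{defect}
I-\Phi_{q,T}(I)=\delta I-u(T)-u(T)^*-\sum_\sigma v_\sigma(T)v_\sigma(T)^*.
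\end{equation}
Let $A:\CC^n\to\CC^\Sigma$ and $\ell:\CC^n\to\CC$ be the derivatives at $\zeta$ of $(v_\sigma)_\sigma$ and of $u$. Since $\Sigma$ contains all the generators, $A$ is bounded below, uniformly in $\zeta$. Also $\ell(\zeta)=\sum|\sigma|a_\sigma|\zeta_\sigma|^2\geq1/2$. With respect to the inner product $\langle A\,\cdot,A\,\cdot\rangle$, choose an orthonormal basis $\xi_2,\ldots,\xi_n$ of $\ker\ell$, and $\xi_1\perp\ker\ell$ with $\ell(\xi_1)=1$. These vectors are bounded uniformly in $\zeta$, because $\|A\xi_1\|\leq\|A\zeta\|/\ell(\zeta)$.

By \eqref{uz}, the element $\delta-u=1-u_\zeta$ is invertible in $F_\bq^\infty$. For $j\geq2$, put $w_j:=\sum_\sigma\overline{(A\xi_j)_\sigma}\,v_\sigma$, and define
$$
Y_1:=(\delta-u)^{-1}u,\qquad Y_j:=\sqrt\delta\,(\delta-u)^{-1}w_j.
$$
The vectors $A\xi_j$, $j\geq2$, are orthonormal, so $\sum w_jw_j^*\leq\sum v_\sigma v_\sigma^*$. Applying \eqref{defect} to the universal model, we obtain
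$$
(\delta-u)(\delta-u)^*-uu^*-\delta\sum_{j\geq2}w_jw_j^*\geq\delta\Big(\delta-u-u^*-\sum_\sigma v_\sigma v_\sigma^*\Big)\geq0.
$$
Thus $\sum Y_jY_j^*\leq I$. Moreover, $Y(\zeta)=0$, $Y_1'(\zeta)=\delta^{-1}\ell$, and $Y_j'(\zeta)=\delta^{-1/2}\langle A\,\cdot,A\xi_j\rangle$ for $j\geq2$.

Next, let $R_j:=r(I+rS_1)^{-1}S_j\in F_n^\infty$. Since $I-R_1=(I+rS_1)^{-1}$, we have
\begin{equation}\label{siegel}
I-R_1-R_1^*-\sum_{j\geq2}R_jR_j^*=(I+rS_1)^{-1}\Big(I-r^2\sum_{j\geq1}S_jS_j^*\Big)(I+rS_1^*)^{-1}\geq\frac{1-r}{1+r}\,I.
\end{equation}
For $\xi\in\CC^n$ and an operator $R$, let $\xi\otimes R$ be the $n$-tuple obtained by multiplying $R$ by the coordinates of $\xi$. Let $u_2$ be the quadratic part of the noncommutative polynomial $u(\zeta+Z)$. Set
$$
R':=\sum_{j\geq2}\xi_j\otimes R_j,\qquad
X:=\zeta\otimes I+\sqrt\delta\,R'+\delta\,\xi_1\otimes\big(R_1-u_2(R')\big).
$$
Expanding at $\zeta$, we find
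$$
u(X)=\delta R_1+O(\delta^{3/2}),\qquad
\sum_\sigma v_\sigma(X)v_\sigma(X)^*=\delta\sum_{j\geq2}R_jR_j^*+O(\delta^{3/2})
$$
in operator norm, with constants depending only on $q$ and $r$. By \eqref{defect} and \eqref{siegel},
$$
I-\Phi_{q,X}(I)\geq\delta\Big(\frac{1-r}{1+r}-O(\sqrt\delta)\Big)I.
$$
This gives (i) for small $\delta$. Finally, $X(0)=\zeta$, and $X'(0)$ sends the standard basis of $\CC^n$ to $r\delta\xi_1,r\sqrt\delta\,\xi_2,\ldots,r\sqrt\delta\,\xi_n$. Hence $Y'(\zeta)X'(0)=rI$.
\end{proof}

We need three theorems of H.~Cartan on bounded domains; see \cite[Chapters 5 and 9]{N}.
\begin{enumerate}
\item[(C1)] The automorphism group of a bounded domain is a Lie group, and its action is smooth and proper.
\item[(C2)] The identity component of $\Aut(\Omega_1\times\cdots\times\Omega_k)$ consists of {\it product maps} $\psi_1\times\cdots\times\psi_k$, with $\psi_i\in\Aut(\Omega_i)$.
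\item[(C3)] A biholomorphic map between bounded circular domains which sends $0$ to $0$ is linear.
\end{enumerate}

\begin{theorem}\label{origin}
Let $\Theta:F_\bq^\infty\to F_\bp^\infty$ be an isomorphism. If the $i$th component of $\widehat\Theta(0)$ is nonzero, then $q_i$ is of ball type.
\end{theorem}

\begin{proof}
Let $H\subset\Aut(\Omega_\bq)$ be the group generated by $\TT_\bq$ and $\TT':=\widehat\Theta\,\TT_\bp\widehat\Theta^{-1}$. Its elements are induced by automorphisms of $F_\bq^\infty$. It is connected, so by (C2) it consists of product maps and acts on $\Omega_i$. Let $O$ be the orbit of $0\in\Omega_i$. The only fixed point of $\TT'$ is $\widehat\Theta(0)$. If $O=\{0\}$, we would get a second one by replacing the $i$th component of $\widehat\Theta(0)$ by $0$. Hence $O\neq\{0\}$.

We claim that $\sup_O\rho_i=1$. Otherwise, by (C1), the closure $K$ of the image of $H$ in $\Aut(\Omega_i)$ is a compact connected Lie group, and $K\cdot0$ is a compact connected submanifold of $\CC^{n_i}$. Its tangent space at $0$ is invariant under rotations, so it is a complex subspace. By homogeneity, all its tangent spaces are complex. Thus $K\cdot0$ is a compact connected complex submanifold of $\CC^{n_i}$, that is, a point. This contradiction proves the claim.

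Fix $0<r<1$ and put $n:=n_i$. By the claim, there are $\Gamma\in\Aut(F_\bq^\infty)$ and $\lambda\in\Omega_\bq$ such that $\widehat\Gamma$ is a product map, $\widehat\Gamma(\lambda)=0$, and $1-\rho_i(\lambda_i)<\delta_0$. Let $X$ and $Y$ be given by Lemma \ref{scale} for $\zeta=\lambda_i$. The tuple ${\bf T}$ with $T_i:=X$ and $T_l:=\lambda_l\otimes I$ for $l\neq i$ is a pure element of ${\bf D_q}$. By Theorem \ref{popescu}, its Berezin transform is a contractive homomorphism ${\bf B_T}:F_\bq^\infty\to F_n^\infty$. By Lemma \ref{alg}(ii),
$$
{\bf B_T}[\varphi](\mu)=\varphi(\lambda_1,\ldots,X(\mu),\ldots,\lambda_k)
$$
for $\mu$ near $0$. It follows that ${\bf B_T}\circ\Gamma$ is centered, and that ${\bf B_T}[Y_l]\equiv rS_l$ modulo $J_2$.

Since $\widehat\Gamma$ is a product map and $Y'(\zeta)$ is invertible, the elements $\Gamma^{-1}(Y_l)$ vanish at $0$ and their linear parts form a basis of the span of $Z_{i,1},\ldots,Z_{i,n}$. Choose $f_j=\sum_ld_{jl}Y_l$ such that
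$$
\Gamma^{-1}(f_j)\equiv Z_{i,j}\pmod{J_2}.
$$
Applying the centered homomorphism ${\bf B_T}\circ\Gamma$, we get
$$
{\bf B_T}[\Gamma(Z_{i,j})]\equiv r\sum_ld_{jl}S_l\pmod{J_2}.
$$
Put $t_j:=(\sum_l|d_{jl}|^2)^{1/2}>0$. Then $\|f_j\|\leq t_j$, and $\sum_ld_{jl}S_l$ is $t_j$ times an isometry. For $\sigma\in\FF_n^+$, let $f_\sigma$ and $t_\sigma$ be the corresponding products. The lowest term of $\Gamma^{-1}(f_\sigma)$ is $Z_{i,\sigma}$, and the lowest term of ${\bf B_T}[\Gamma(Z_{i,\sigma})]$ has norm $r^{|\sigma|}t_\sigma$. As $\|Z_{i,\sigma}\|=\|Z_{i,\sigma}\|_2=b_{i,\sigma}^{-1/2}$, we deduce that
$$
\|\Gamma\|^{-1}r^{|\sigma|}t_\sigma\leq b_{i,\sigma}^{-1/2}\leq\|\Gamma^{-1}\|\,t_\sigma.
$$
Replace $\sigma$ by $\sigma^N$, take $N$th roots, and let $N\to\infty$. This gives $r^{|\sigma|}t_\sigma\leq\tau_\bq(\sigma)^{-1/2}\leq t_\sigma$. Since $\sigma\mapsto t_\sigma$ is multiplicative,
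$$
r^{2|\sigma\sigma'|}\leq\frac{\tau_\bq(\sigma\s'igma)}{\tau_\bq(\sigma)\tau_\bq(\sigma')}\leq r^{-2|\sigma\sigma'|},\qquad\sigma,\sigma'\in\FF_n^+,
$$
where the numerator is $\tau_\bq$ evaluated at the product $\sigma\sigma'$. The middle term does not depend on $r$. Letting $r\to1$ completes the proof.
\end{proof}

\section{Isomorphisms and classification}

We now describe all isomorphisms between the Hardy algebras and obtain a complete invariant.

A {\it linear isomorphism} is a bijective linear substitution of variables $\Lambda$ which maps the span of each block onto the span of a block, and which is bounded and invertible as an operator from $F_\bq^2$ to $F_\bp^2$. Since $\Lambda(\varphi h)=\Lambda(\varphi)\Lambda(h)$, this operator implements the isomorphism $\varphi\mapsto\Lambda(\varphi)$ of $F_\bq^\infty$ onto $F_\bp^\infty$.

Suppose that $q_i$ is of ball type, and let $\bq'$ be obtained from $\bq$ by replacing $q_i$ by $Z_{i,1}+\cdots+Z_{i,n_i}$. By \eqref{tau}, the substitution $Z_{i,j}\mapsto\tau_\bq(g_j)^{-1/2}Z_{i,j}$ in the $i$th block is a linear isomorphism of $F_\bq^\infty$ onto $F_{\bq'}^\infty$. The space $F_{\bq'}^2$ is the tensor product of the spaces belonging to the individual blocks, and $F_{\bq'}^\infty$ is the WOT-closed algebra generated by the variables. Hence the M\"obius automorphisms of $F_{n_i}^\infty$ extend to $F_{\bq'}^\infty$, and can be transferred to $F_\bq^\infty$.

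We call products of such automorphisms, over the blocks of ball type, the {\it M\"obius automorphisms} of $F_\bq^\infty$. They are implemented by invertible operators. The induced maps act transitively on the product of the $\Omega_i$ of ball type, and trivially on the other factors.

\begin{theorem}\label{main}
Every algebra isomorphism $\Theta:F^\infty({\bf D_q^m})\to F^\infty({\bf D_p^l})$ has the form
$$
\Theta(\varphi)=U\,\Lambda(\Psi(\varphi))\,U^{-1},
$$
where $\Psi$ is a M\"obius automorphism, $\Lambda$ is a linear isomorphism, and $U$ is invertible in $F^\infty({\bf D_p^l})$. In particular, $\Theta$ is completely bounded and $w^*$-continuous. If all entries of $\bm$ and ${\bf l}$ equal $1$, then $\Theta$ is implemented by an invertible operator from $F_\bq^2$ onto $F_\bp^2$.
\end{theorem}

\begin{proof}
By Proposition \ref{indep}, it suffices to consider $\Theta:F_\bq^\infty\to F_\bp^\infty$. Theorem \ref{origin} provides a M\"obius automorphism $\Psi$ with $\widehat\Psi(0)=\widehat\Theta(0)$. Replacing $\Theta$ by $\Theta\Psi^{-1}$, we may assume that $\widehat\Theta(0)=0$. By (C3), $M:=\widehat\Theta$ is linear.

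We show that $M$ permutes the blocks. By (C2), the group $M\TT_\bp M^{-1}$ leaves each block $\CC^{n_i}$ invariant. So $E_i:=M^{-1}\CC^{n_i}$ is invariant under $\TT_\bp$, and is therefore spanned by coordinate axes. A vector lies in $\Omega_\bp$ if and only if all its components in the spaces $E_i$ do. Suppose that two axes from one block of $\bp$ lie in different spaces $E_i$, and let $\rho$ be the defining function of that block. Choose points $\mu,\mu'\in\Omega_\bp$ on these axes with $\rho(\mu),\rho(\mu')>1/2$. Then $\mu+\mu'\in\Omega_\bp$, although $\rho(\mu+\mu')\geq\rho(\mu)+\rho(\mu')>1$. This contradiction shows that $M$ maps each block into a block. The same holds for $M^{-1}$.

Let $\Lambda$ be the substitution which sends $Z_{i,j}$ to the linear part of $\Theta(Z_{i,j})$. By the preceding paragraph, it maps the spaces of multihomogeneous polynomials bijectively to the corresponding spaces for $\bp$. If $g$ is multihomogeneous, then $\Lambda(g)$ is the lowest term of $\Theta(g)$. By Lemma \ref{weights},
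$$
\|\Lambda(g)\|_2\leq\|\Theta(g)\|\leq\|\Theta\|\,\|g\|_2.
$$
Different multidegrees are orthogonal, so $\Lambda:F_\bq^2\to F_\bp^2$ is bounded. Its inverse arises in the same way from $\Theta^{-1}$. Thus $\Lambda$ is a linear isomorphism. The automorphism $\Theta\Lambda^{-1}$ of $F_\bp^\infty$ satisfies condition (iii) of Theorem \ref{inner}, so it is inner.
\end{proof}

\begin{corollary}
If $q_i=Z_{i,1}+\cdots+Z_{i,n_i}$ for all $i$, then, for every $\bm$,
$$
\Aut(F^\infty({\bf D_q^m}))/\Inn(F^\infty({\bf D_q^m}))\cong\Aut(\BB_{n_1}\times\cdots\times\BB_{n_k}).
$$
\end{corollary}

\begin{proof}
By Theorem \ref{inner}, the kernel of $\Theta\mapsto\widehat\Theta^{-1}$ consists of the inner automorphisms. The automorphism group of a product of balls is generated by the automorphisms of the factors and the permutations of factors of equal dimension. All these are induced by automorphisms of $F_\bq^\infty$.
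\end{proof}

The use of conjugate tori in the next proof comes from the classification of Reinhardt domains \cite{Su}, which was applied to the isometric problem in \cite{AL1}, \cite{AL2}.

\begin{theorem}\label{class}
The algebras $F^\infty({\bf D_q^m})$ and $F^\infty({\bf D_p^l})$ are isomorphic if and only if there are a monoid isomorphism $\pi:P_\bq\to P_\bp$ and a multiplicative function $t:P_\bq\to(0,\infty)$ such that
\begin{equation}\label{inv}
\tau_\bp(\pi(\alpha))=t(\alpha)\,\tau_\bq(\alpha),\qquad\alpha\in P_\bq.
\end{equation}
\end{theorem}

\begin{proof}
If \eqref{inv} holds, then $Z_\alpha\mapsto t(\alpha)^{1/2}Z_{\pi(\alpha)}$ is multiplicative. By \eqref{tau}, it is a bounded invertible operator from $F_\bq^2$ to $F_\bp^2$. It therefore implements an isomorphism.

Conversely, if the algebras are isomorphic, Theorem \ref{main} gives a linear isomorphism $\Lambda:F_\bq^\infty\to F_\bp^\infty$. Let $K\subset\prod GL_{n_i}(\CC)$ be the group of linear automorphisms of $F_\bq^\infty$ which preserve each block. For $L\in K$ and multihomogeneous $g$, relation \eqref{mh} gives
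$$
\kappa^{1-N}\|Lg\|_2^N\leq\|L(g^N)\|_2\leq\|L\|_{B(F_\bq^2)}\|g\|_2^N,\qquad N\geq1.
$$
Hence $\|Lg\|_2\leq\kappa\|g\|_2$. It follows that $K$ is defined by the conditions $\kappa^{-1}\|g\|_2\leq\|Lg\|_2\leq\kappa\|g\|_2$ for all multihomogeneous $g$, so $K$ is compact.

The diagonal torus $\TT_\bq$ is a maximal torus of $K$, and $\Lambda^{-1}\TT_\bp\Lambda\subset K$ is a torus of the same dimension. They are therefore conjugate in $K$. After composing $\Lambda$ with an element of $K$, we may assume that they coincide. Then $\Lambda$ maps each variable to a scalar multiple of a variable. Thus $\Lambda(Z_\alpha)=d(\alpha)Z_{\pi(\alpha)}$, where $\pi$ is a monoid isomorphism and $d$ is multiplicative. The ratios $\|\Lambda(Z_{\alpha^N})\|_2/\|Z_{\alpha^N}\|_2$ are bounded above and away from zero. Taking $N$th roots, we obtain \eqref{inv} with $t=|d|^2$.
\end{proof}

The scalar domain does not determine the algebra. For $0\leq s\leq1$, the polynomials
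$$
Z_1+Z_2+sZ_1Z_2+(2-s)Z_2Z_1
$$
all have the same scalar domain, and $\tau(g_1)=\tau(g_2)=1$. The weights $x_N$ of the initial segments of $g_1g_2g_1g_2\cdots$ satisfy $x_N=x_{N-1}+sx_{N-2}$ for even $N$, and $x_N=x_{N-1}+(2-s)x_{N-2}$ for odd $N$. Hence $\tau(g_1g_2)=\tau(g_2g_1)$ is the larger root of $x^2-3x+s(2-s)$. By Theorem \ref{class}, the corresponding Hardy algebras are pairwise nonisomorphic.

\section{Outer automorphisms of the noncommutative disc algebra}

We show that Theorem \ref{inner} fails for the norm closed algebra $\cA_n$, $n\geq2$. As before, an automorphism $\Theta$ of $\cA_n$ is called quasi-inner if $\Theta(a)(\lambda)=a(\lambda)$ for all $a\in\cA_n$ and $\lambda\in\BB_n$.

The reason for the failure is that $\cA_n$ has nontrivial asymptotically central sequences. Our construction is suggested by the presence of self-adjoint parts in free semigroup algebras \cite{DKP}, \cite{R}. The convexity argument is the one used for quasicentral approximate units \cite{Ar}.

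\begin{lemma}\label{central}
For every even $s\geq2$ there are $u_s\in\cA_n$ and a state $\phi_s$ of $\cE:=C^*(S_1,\ldots,S_n)$ such that
$$
\|u_s\|\leq1,\qquad u_s(0)=0,\qquad|\phi_s(u_s)-1|<3/s,\qquad\|[u_s,S_l]\|<3/s\quad(1\leq l\leq n).
$$
\end{lemma}

\begin{proof}
We work in the universal representation of $\cE$. Let $\cA^0:=\{a\in\cA_n:a(0)=0\}$, and let $\cN$ be its $w^*$-closure in $\cE^{**}$. This is an $\cA_n$-bimodule. With $\omega:=g_1^sg_2$, put
$$
V:=n^{-s/2}\sum_{|\sigma|=s}S_\omega S_\sigma S_\sigma\in\cA^0.
$$
Then $V$ is a nonunitary isometry, so some state of $\cE$ takes the value $1$ at $V$. Hence the projection $Q$ onto $\ker(I-V)$ is nonzero. By the mean ergodic theorem, $Q$ is the strong limit of $N^{-1}(V+\cdots+V^N)$. Thus $Q\in\cN$, and $Q=VQ=QV^*$.

For $|\sigma|=s$ we have $V^*S_\omega S_\sigma=n^{-s/2}S_\sigma^*$. Therefore
$$
QS_\sigma^*=n^{s/2}QS_\omega S_\sigma\in\cN.
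$$
Multiplying on the right by $S_\gamma$, where $\sigma=\gamma\alpha$, we see that $QS_\alpha^*\in\cN$ whenever $|\alpha|\leq s$. Consequently,
$$
Q_j:=\sum_{|\alpha|=j}S_\alpha QS_\alpha^*\in\cN,\qquad0\leq j\leq s.
$$
By \eqref{marker}, $S_\omega^*S_\alpha S_\omega=0$ for $1\leq|\alpha|\leq s$. For these $\alpha$ we get $QS_\alpha Q=QV^*S_\alpha VQ=0$. It follows that $Q_0,\ldots,Q_s$ are nonzero, mutually orthogonal projections. Moreover, $Q_{j+1}S_l=S_lQ_j$.

Let $\theta_j:=1-|2j/s-1|$ and $y:=\sum_{j=0}^s\theta_jQ_j\in\cN$. Then $\|y\|=1$, and a unit vector in the range of $Q_{s/2}$ gives a state $\phi_s$ with $\phi_s(y)=1$. Since $\theta_0=\theta_s=0$,
$$
[y,S_l]=S_l\sum_{j=0}^{s-1}(\theta_{j+1}-\theta_j)Q_j,\qquad\text{so that}\qquad\|[y,S_l]\|\leq2/s.
$$
In $\cE^n\oplus\CC$ with the maximum norm, consider the convex set
$$
\{([a,S_1],\ldots,[a,S_n],\phi_s(a)-1):\ a\in\cA^0,\ \|a\|\leq1\}.
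$$
By Goldstine's theorem, its $w^*$-closure in the bidual contains the element corresponding to $y$, which has norm at most $2/s$. By the Hahn--Banach theorem, the set must meet the open ball of radius $3/s$. This gives $u_s$.
\end{proof}

\begin{lemma}\label{step}
Let $\cF\subset\cA_n$ be finite and $0<\epsilon<1$. There are $\Gamma\in\Inn(\cA_n)$ and $a\in\cA_n$ with $\|a\|=1$ such that
$$
\|\Gamma^{\pm1}\|\leq1+\epsilon,\qquad\|\Gamma^{\pm1}(x)-x\|\leq\epsilon\quad(x\in\cF),\qquad\|\Gamma(a)-a\|\geq1.
$$
\end{lemma}

\begin{proof}
For $0<r<1$, the function
$$
f(z):=\exp\Big({\rm i}\pi\,\frac{\log(1-rz)}{\log(1-r)}\Big)
$$
is analytic near the closed unit disc, with $f(0)=1$ and $f(1)=-1$. Since $|\arg(1-rz)|\leq\pi/2$, we can fix $r$ so close to $1$ that $|f|^{\pm1}\leq(1+\epsilon)^{1/2}$ on the disc. By von Neumann's inequality, $v:=f(u_s)$ is invertible in $\cA_n$ and $\|v^{\pm1}\|\leq(1+\epsilon)^{1/2}$. Also $v(0)=1$.

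As $s\to\infty$, Lemma \ref{central} gives $\|[f(u_s),x]\|\to0$ for every $x\in\cA_n$. It also gives $\phi_s(f(u_s))\to-1$, because the GNS vector of $\phi_s$ is asymptotically fixed by the contraction $u_s$. Fix $s$ so large that $\|v-1\|>3/2$ and that $\Gamma:=v(\cdot)v^{-1}$ has the first two required properties.

By \eqref{marker} and polynomial approximation, $S_{\omega_N}^*vS_{\omega_N}\to I$ in norm. Thus $S_{\omega_N}^*[v,S_{\omega_N}]\to I-v$ as $N\to\infty$. For $a:=S_{\omega_N}$ with $N$ large, we obtain $\|\Gamma(a)-a\|\geq\|[v,a]\|/\|v\|\geq1$.
\end{proof}

The passage from central sequences to outer automorphisms is familiar for $C^*$-algebras; see \cite{Ph}.

\begin{theorem}\label{disc}
Let $n\geq2$.
\begin{enumerate}
\item[(i)] Every quasi-inner automorphism of $\cA_n$ has the form $a\mapsto UaU^{-1}$, with $U$ invertible in $F_n^\infty$.
\item[(ii)] The quasi-inner automorphisms of $\cA_n$ form continuum many classes modulo $\Inn(\cA_n)$.
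\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma \ref{alg}(iii) and Johnson's theorem, the automorphisms of $\cA_n$ are bounded. Part (i) now follows from Proposition \ref{formal}, Lemma \ref{bounded}(ii), and the density of the polynomials.

To prove (ii), we choose $\Gamma_j$ and $a_j$ inductively by Lemma \ref{step}, with $\epsilon=10^{-j}$. For $e\in\{0,1\}^\NN$, write $\Theta_{e,j}:=\Gamma_1^{e_1}\cdots\Gamma_j^{e_j}$. At step $j$, we take for $\cF$ the finite set consisting of $a_1,\ldots,a_{j-1}$, the generators $S_l$, and the elements $\Theta_{e,j-1}^{-1}(S_l)$ for all $e$ and $l$.

Then $\|\Theta_{e,j}^{\pm1}\|\leq2$, and the sequences $\Theta_{e,j}^{\pm1}(S_l)$ are Cauchy. Hence $\Theta_{e,j}$ and $\Theta_{e,j}^{-1}$ converge pointwise in norm to mutually inverse automorphisms $\Theta_e$ and $\Theta_e^{-1}$. As a pointwise limit of inner automorphisms, $\Theta_e$ is quasi-inner.

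Suppose that $e$ and $e'$ first differ at $j$. Then $\|\Theta_{e,j}(a_j)-\Theta_{e',j}(a_j)\|\geq1/2$. On the other hand,
$$
\|\Theta_e(a_j)-\Theta_{e,j}(a_j)\|\leq2\sum_{l>j}10^{-l}<1/8,
$$
and the same holds for $e'$. Therefore $\|\Theta_e-\Theta_{e'}\|>1/4$. Since $\cA_n$ is separable, each coset of $\Inn(\cA_n)$ is separable in the operator norm, and so contains only countably many $\Theta_e$. Thus the $\Theta_e$ meet continuum many cosets. There cannot be more, since an automorphism is determined by its values at $S_1,\ldots,S_n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL1} A.~Arias and F.~Latr\'emoli\`ere, Isomorphisms of non-commutative domain algebras, {\it J. Operator Theory} {\bf 66} (2011), 425--450.

\bibitem{AL2} A.~Arias and F.~Latr\'emoli\`ere, Classification of noncommutative domain algebras, {\it C. R. Math. Acad. Sci. Paris} {\bf 350} (2012), 609--611.

\bibitem{Ar} W.~Arveson, Notes on extensions of $C^*$-algebras, {\it Duke Math. J.} {\bf 44} (1977), 329--355.

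\bibitem{DKP} K.~R.~Davidson, E.~Katsoulis, and D.~R.~Pitts, The structure of free semigroup algebras, {\it J. Reine Angew. Math.} {\bf 533} (2001), 99--125.

\bibitem{DP} K.~R.~Davidson and D.~R.~Pitts, The algebraic structure of non-commutative analytic Toeplitz algebras, {\it Math. Ann.} {\bf 311} (1998), 275--303.

\bibitem{HM} L.~Huang and M.~Ma, preprint on derivations of free semigroupoid algebras.

\bibitem{J} B.~E.~Johnson, The uniqueness of the (complete) norm topology, {\it Bull. Amer. Math. Soc.} {\bf 73} (1967), 537--539.

\bibitem{N} R.~Narasimhan, {\it Several Complex Variables}, University of Chicago Press, 1971.

\bibitem{Ph} J.~Phillips, Outer automorphisms of separable $C^*$-algebras, {\it J. Funct. Anal.} {\bf 70} (1987), 111--116.

\bibitem{Po-von} G.~Popescu, Von Neumann inequality for $(B(\cH)^n)_1$, {\it Math. Scand.} {\bf 68} (1991), 292--304.

\bibitem{Po-aut} G.~Popescu, Free holomorphic automorphisms of the unit ball of $B(\cH)^n$, {\it J. Reine Angew. Math.} {\bf 638} (2010), 119--168.

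\bibitem{Po-class} G.~Popescu, Free biholomorphic classification of noncommutative domains, {\it Int. Math. Res. Not.} (2011), 784--850.

\bibitem{Po-poly} G.~Popescu, Berezin transforms on noncommutative polydomains, {\it Trans. Amer. Math. Soc.} {\bf 368} (2016), 4357--4416.

\bibitem{Po-polyball} G.~Popescu, Holomorphic automorphisms of noncommutative polyballs, {\it J. Operator Theory} {\bf 76} (2016).

\bibitem{R} C.~J.~Read, A large weak operator closure for the algebra generated by two isometries, {\it J. Operator Theory} {\bf 54} (2005), 305--316.

\bibitem{Ro} J.-P.~Rosay, Sur une caract\'erisation de la boule parmi les domaines de $\CC^n$ par son groupe d'automorphismes, {\it Ann. Inst. Fourier} {\bf 29} (1979), 91--97.

\bibitem{SSS} G.~Salomon, O.~M.~Shalit, and E.~Shamovich, Algebras of noncommutative functions on subvarieties of the noncommutative ball: the bounded and completely bounded isomorphism problem, {\it J. Funct. Anal.} {\bf 278} (2020), 108427.

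\bibitem{Su} T.~Sunada, Holomorphic equivalence problem for bounded Reinhardt domains, {\it Math. Ann.} {\bf 235} (1978), 111--128.

\bibitem{V} D.~Voiculescu, Symmetries of some reduced free product $C^*$-algebras, Lecture Notes in Math. {\bf 1132}, Springer, 1985, 556--588.

\bibitem{W} B.~Wong, Characterization of the unit ball in $\CC^n$ by its automorphism group, {\it Invent. Math.} {\bf 41} (1977), 253--257.

\end{thebibliography}

\end{document}
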